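# Hyperbolic components are aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor proved that hyperbolic components with connected Julia set are cells. We prove that every hyperbolic component of polynomials, or of fixed-point-marked rational maps, is a K(π,1), whether or not the Julia set is connected. We also prove that its fundamental group embeds in the mapping class group of the sphere relative to the Julia set. For the polynomial shift locus, this answers two questions of Calegari in every degree.

## 1. Introduction

Fix d ≥ 2. Let 𝒫^d be the space of monic centered polynomials of degree d. Let ℳ^d be the moduli space of degree d rational maps with an ordered list of their fixed points [M]. A map is *hyperbolic* if every critical orbit converges to an attracting cycle, possibly ∞. The connected components of the hyperbolic locus are complex manifolds. We represent a hyperbolic point of ℳ^d by the map whose first three fixed points are 0, 1, ∞.

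### Previous results

- Milnor [M] proved that a hyperbolic component with connected Julia set is a cell. Rees [R] had described the components of quadratic rational maps.
- Wang and Yin [WY] posed the problem of the global topology of general components. They proved that components whose Julia sets are Cantor sets of circles are finite quotients of ℝ^a × 𝕋^b.
- The *shift locus* 𝒮_d ⊂ 𝒫^d is the component on which all critical points escape (see [BH, DP]). Its fundamental group surjects onto the automorphism group of the one-sided shift [BDK].
- Calegari [C1] proved that 𝒮₃ and 𝒮₄ are K(π,1) spaces, and suggested that this holds in every degree. He also raised the question of injectivity of the monodromy of 𝒮_d, and observed that it would make π₁(𝒮_d) left-orderable [C2, §§2.8–2.9].

To my knowledge, asphericity of 𝒮_d was open for all d ≥ 5, and no general result was known for disconnected Julia sets.

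### New results

Let Mod(Ĉ,J) be the group of orientation-preserving homeomorphisms of the sphere that preserve J, modulo isotopy rel J. The motion of the Julia set over a hyperbolic component H defines a *monodromy* π₁(H,f) → Mod(Ĉ,J(f)).

**Theorem A.** *Let H be any hyperbolic component of 𝒫^d or ℳ^d.*

1. *The universal cover of H is contractible.*
2. *The monodromy π₁(H,f) → Mod(Ĉ,J(f)) is injective.*

Consequently, every hyperbolic component of the unmarked moduli space is a quotient of a contractible manifold by a properly discontinuous group.

**Corollary B.** *For every d, the shift locus 𝒮_d is a K(π,1). Its fundamental group embeds in the mapping class group of the plane minus a Cantor set, and is left-orderable.*

The corollary follows because the monodromy of 𝒮_d factors through that mapping class group. Left-orderability then follows from Calegari's observation.

### Method

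Milnor's idea is to replace a map by a model of its dynamics on finitely many Fatou components, to contract the space of models, and to return to parameter space by quasiconformal surgery. His models are Blaschke products.

Our models are branched covers between planar surfaces, and two new arguments contract the model space. Section 3 shows that families of such covers are as flexible as families of continuous maps, even under nested constraints. Section 5 expresses attraction by such constraints, and interpolates between them by intersecting subgroups of a free group. Sections 4 and 6 pass from rational maps to models and back.

## 2. Conventions and standard facts

Surfaces are oriented and planar, and compact unless stated otherwise. Homeomorphisms, embeddings and branched covers preserve orientation. Branched covers are unbranched at the boundary. Spaces of continuous maps have the uniform topology. A *family* is continuously parametrized by a compact polyhedron.

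We use the following facts.

**(F1) Isotopy extension.** Restricting homeomorphisms of a surface to a subsurface, a curve system or a point is a Serre fibration [Y]. The same holds smoothly. In particular, a family of such objects over a contractible base can be made constant by ambient homeomorphisms.

**(F2)** The following spaces are weakly contractible (Alexander, Kneser, Smale; see [Ha, Gr]):

- homeomorphisms of the sphere fixing three points;
- homeomorphisms of a closed disk fixing one interior point and one boundary point;
- smooth unparametrized disks in a surface that contain a given point in their interior;
- smooth unparametrized multicurves in a given isotopy class, with no null-homotopic component, in a surface with boundary.

The spaces of topological and of conformal embeddings of m disjoint disks in the sphere are both weakly equivalent to Fr_m, the space of m distinct points with nonzero tangent vectors.

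**(F3)** The Julia set of a hyperbolic map g has zero area and is uniformly perfect [MR]. Hence it has positive capacity, and the injectivity radius of the hyperbolic metric on the Fatou set is bounded below. For g′ near g there are uniformly quasiconformal homeomorphisms w_{g′}, continuous in g′, with w_g = id, that conjugate g to g′ on a fixed neighborhood of J(g). This is the stability of hyperbolic Julia sets; see [MSS].

**(F4)** The Douady–Earle extension E takes circle homeomorphisms to diffeomorphisms of the disk 𝔻. It commutes with Möbius transformations on both sides. It is continuous from the uniform topology to the C^∞ topology on compact sets [DE].

**(F5)** If Beltrami coefficients with norms at most c < 1 converge almost everywhere, their normalized solutions converge uniformly [AB]. Normalized Riemann maps of a continuous family of Jordan domains vary continuously on the closed disk (Radó).

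We also need a continuous form of Stoïlow's factorization.

**Lemma 2.1.** *Every branched cover G of the sphere is uniquely R∘h, with R rational and h a homeomorphism fixing 0, 1, ∞. Both R and h depend continuously on G.*

*Proof.* Existence and uniqueness follow from uniformization. Let G_j = R_j h_j → G. We may assume that G = R.

On a disk where R is univalent, a degree count shows that G_j is eventually injective on any smaller disk. So there are embeddings u_j → id, defined on an exhaustion of the complement of the critical points, with G_j u_j = R. The maps h_j u_j are univalent.

Choose Möbius maps m_j so that m_j h_j u_j fixes three given regular points. Every limit is univalent on a finitely punctured sphere and fixes three points, so it is the identity. Thus m_j h_j → id off a finite set, and hence uniformly, since these are homeomorphisms. It follows that m_j → id, h_j → id and R_j → R. ∎

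## 3. Flexibility of planar branched covers

Let S and L be connected surfaces with nonempty boundary. Let β: ∂S → ∂L be an orientation-preserving covering of degree n ≥ 1.

Write Map(S,L) for the space of continuous extensions F of β with F⁻¹(∂L) = ∂S. Write Br(S,L) for the subspace of branched covers. Since L is aspherical and ∂S ≠ ∅, the components of Map(S,L) are weakly contractible.

We also allow *degree zero*. In that case S is a sphere, Map(S,L) consists of the maps to int L, and Br(S,L) means the constant maps.

**Theorem 3.1.** *The inclusion Br(S,L) → Map(S,L) is a weak homotopy equivalence.*

For statements of this kind at the level of π₀, see Edmonds [Ed] and Gabai–Kazez [GK].

### 3.1. Disk targets

The next lemma replaces Milnor's cell of Blaschke products.

**Lemma 3.2.** *If L is a disk and n ≥ 1, then Br(S,L) is weakly contractible. Hence Theorem 3.1 holds for L.*

*Proof.* Take L to be the closed unit disk. Cap S to a sphere with a union D of m disks. Extend β by z^{−k_i} on the i-th disk, where k_i is its degree on that boundary circle. Then Br(S,L) is the space of degree n branched covers of the sphere with these values on D.

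Let 𝒳 be the space of pairs (R,e), where R is rational of degree n, e: D → Ĉ is an embedding, and R∘e = z^{−k_i} on the i-th disk. Equivalently, R has poles of orders k_i, with tangent vectors normalizing the leading coefficients, and all its finite critical values lie in 𝔻.

Scaling R by a small positive constant shows that dropping the condition on critical values does not change the weak homotopy type. Without that condition, partial fractions give an affine bundle over Fr_m. By (F2), the map 𝒳 → Emb(D,Ĉ) is a weak equivalence.

Pull back the fibration Homeo(Ĉ) → Emb(D,Ĉ) along this map. We obtain a weak equivalence

{(R,h) : R∘h ∈ Br(S,L)} → Homeo(Ĉ).

It is equivariant for the Möbius group, and each side is the product of that group with the subspace where h fixes 0, 1, ∞. On the left this subspace is Br(S,L), by Lemma 2.1. On the right it is weakly contractible. ∎

### 3.2. Completing a partial cover

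View a family (F_b), b ∈ B, as a map F: B×S → B×L. Let Z ⊂ B×L be closed.

- F is *positive at* (b,z) if F_{b′} is a branched covering germ at z′ for all (b′,z′) near (b,z).
- F is *positive over* Z if it is positive at every point of F⁻¹(Z). By compactness, it is then positive over a neighborhood of Z.
- A deformation of F is *stationary over* Z if, for some neighborhood O of Z, neither F⁻¹(O) nor the restriction of F to it changes.

**Lemma 3.3.** *Let F be a family in Map(S,L) of degree n, positive over a closed set Z ⊃ B×∂L. Assume one of the following:*

*(a) n ≥ 1 and every slice Z_b is connected;*

*(b) Theorem 3.1 holds in all degrees at most n.*

*Then F can be deformed, stationarily over Z, into Br(S,L). If p ∈ S satisfies (b,F_b(p)) ∉ Z for all b, the values F_b(p) can be kept fixed.*

*Proof.* Choose a family of smooth functions ρ_b ≥ 0 on L that vanishes on Z. Require ρ ≥ 1 outside an open set over which F is positive, and also at the points (b,F_b(p)) if p is given.

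For a regular value t ∈ (0,1) of ρ_b, define a subsurface Y_t(b). In case (b), it is {ρ_b ≥ t}. In case (a), it is the closure of the complement of the component of {ρ_b ≤ t} containing Z_b. In case (a) it is a union of disks, because L is planar and Z_b ⊃ ∂L.

Call t suitable at b if, in addition, ∂Y_t(b) contains no critical value of F_b. Suitable values exist at each b, and suitability is an open condition. So we can cover B by polyhedra B₁,…,B_r, with contractible polyhedral neighborhoods O_i, and choose levels t₁ > … > t_r with t_i suitable throughout O_i.

We make F a branched cover over B₁, B₂, … in turn. At step i, write Y = Y_{t_i}(b). Earlier steps have changed F only over int Y. By (F1), over O_i we can identify Y, its preimage, and the covering over ∂Y with fixed objects.

Apply Lemma 3.2 in case (a), or the hypothesis in case (b), to each component of F_b⁻¹(Y). This deforms the restrictions into branched covers, rel boundary and rel the parameters in B₁ ∪ … ∪ B_{i−1}. Cut off the deformation time outside a neighborhood of B_i. Since F is positive over the closure of L∖Y, we now have F_b ∈ Br(S,L) for b ∈ B_i.

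During this step, F_b(p) moves in int Y. By (F1), we can undo its motion by postcomposing with homeomorphisms of Y rel boundary. These can be taken to be the identity at time zero and at the parameters already treated. ∎

### 3.3. Removing circles from preimages of arcs

A *strip* in L is a rectangle [0,1]×[−1,1], with coordinates (x,y), that meets ∂L exactly in its ends x = 0 and x = 1. Its *level arcs* are the sets {y = t}.

Let B be a closed unit ball. Call a family over B *prepared* if F_b ∈ Br(S,L) for |b| ≥ 1/2, and every F_b equals β×id on fixed boundary collars. A family whose restriction to ∂B lies in Br(S,L) can be prepared by a homotopy of pairs: reparametrize B radially and attach thin collars to S and L. We choose smooth structures in which β is a smooth covering.

**Lemma 3.4.** *Let F be a prepared family of degree n ≥ 1. Take finitely many disjoint strips, and a point z₀ ∈ S whose images F_b(z₀) avoid them. Assume that Theorem 3.1 holds in degrees at most n, or that it holds in degrees less than n and z₀ ∈ ∂S.*

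*Then there are finitely many closed sets B_i ⊂ B, disjoint level arcs α_i, and a deformation of F that is constant near ∂B, with the following properties.*

1. *For each strip, the interiors of those B_i for which α_i lies in that strip cover B. If B_i meets ∂B, then α_i has level 0.*
2. *The final family is positive over B×∂L and over each B_i×α_i.*
3. *Suppose C ∋ z₀ is connected and all the initial images F_b(C) miss the strip containing α_i. Then F_b(C) misses α_i throughout the deformation, for b ∈ B_i.*

*Proof.* **Transversality.** For each strip, include the pair consisting of {|b| ≥ 0.6} and the arc of level 0. Positivity already holds for these pairs.

For |b| ≤ 0.8, make F smooth over the levels near [1/2,3/4]. Use a small perturbation supported in |b| < 0.9, over the levels in (1/4,1), and away from ∂S.

By Sard's theorem, for each strip we can cover {|b| ≤ 0.7} by the interiors of small polyhedra B_i, with levels t_i ∈ (1/2,3/4) that are regular for y∘F_b throughout a compact contractible neighborhood B_i⁺. Take the levels distinct, and let α_i be the corresponding arcs.

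For small ε, the substrips |y−t_i| ≤ ε are disjoint. Over B_i⁺, the preimage of the i-th substrip is a union of rectangles and annuli. These vary by isotopy and are fibered by level curves.

Orient the level curves using dy. Since β preserves orientation, they enter S only over one end of the strip and leave S only over the other. So every level arc in a rectangle joins the two ends.

Now change only the x-coordinate of F, by linear interpolation. Make it a diffeomorphism onto [0,1] on each such arc, unchanged near its endpoints. Make it equal to 1/2 on each level circle. Cut this change off in slightly larger substrips and parameter sets. Then F is positive on the rectangles and constant on each level circle of the annuli.

**Pockets.** For each annulus, take its boundary circle γ on the side facing z₀. Take the closed side of γ that does not contain z₀. For fixed i, call the maximal such sets the *i-pockets*, and let W_i(b) be the closure of their complement. For the pairs of level 0, put W_i = S.

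We have three facts:

- On W_i, the family is positive over B_i×α_i.
- Any two pockets are nested or disjoint.
- The circle γ bounding a pocket maps to one point, which lies on no α_j.

It remains to make F positive over α_i on the i-pockets. We treat inner pockets first.

By compactness, there is δ > 0 such that the areas of any two distinct nested pockets differ by more than δ. Cut each B_i having pockets into polyhedra Q. Give each Q a polyhedral neighborhood Q⁺ ⊂ B_i⁺ on which the area of every i-pocket varies by less than δ/2.

A *task* is a pair (Q,P), where P is an i-pocket. Order the tasks by the area of P at a chosen point of Q. Then:

(∗) If b ∈ Q⁺ ∩ Q′⁺ and P′(b) ⊊ P(b), then (Q′,P′) precedes (Q,P).

The task (Q,P) will change F only inside P(b), and only for b ∈ Q⁺. We maintain two properties:

(I) On each W_j, the deformation is stationary over B_j×α_j.

(II) For each completed task (Q′,P′), with P′ a j-pocket, F is positive on P′ over Q′×α_j.

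**Performing a task.** Let P be an i-pocket bounded by γ. Trivialize P over Q⁺. By (∗), F is still constant on γ. So it descends to the surface P/γ, with γ collapsed to a point p.

The degree on P/γ is at most n. It is less than n if z₀ ∈ ∂S, because P then omits a boundary circle of S. Thus Lemma 3.3(b) is available.

Let Z ⊂ Q⁺×L be the union of the following closed sets:

- Q⁺×∂L;
- for each j ≠ i, the set {b ∈ B_j ∩ Q⁺ : γ(b) ⊂ W_j(b)} × α_j;
- (Q′ ∩ Q⁺)×α_i, for each completed task (Q′,P) with the same pocket.

If γ(b) ⊂ W_j(b), then P(b) is covered by W_j(b) and by j-pockets inside P(b). For b ∈ B_j ∩ Q⁺, these pockets have been treated, by (∗). So (I) and (II) show that the family on P/γ is positive over Z. Also (b,F_b(p)) ∉ Z.

Apply Lemma 3.3, keeping F_b(p) fixed, and cut off the deformation outside a neighborhood of Q. This gives (II) for the new task.

To check the older conditions, let j ≠ i and b ∈ B_j ∩ Q⁺. If γ(b) ⊂ W_j(b), the deformation is stationary over α_j. Otherwise P(b) lies inside a j-pocket. It then misses W_j(b), and by (∗) no task for that pocket involving b has been completed. The conditions for index i persist by the choice of Z. So (I) and (II) are preserved.

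After the last task, assertion 2 holds. A set C as in assertion 3 misses the circles bounding the i-pockets, so it lies in W_i(b). Hence (I) gives assertion 3. ∎

*Proof of Theorem 3.1.* We use induction on n. Degree zero follows from the asphericity of L.

For n ≥ 1, it suffices to deform a prepared family into Br(S,L) rel ∂B. Choose strips whose level arcs cut L into a disk, and choose z₀ ∈ ∂S mapping outside them. After Lemma 3.4, the family is positive over

Z = (B×∂L) ∪ (∂B×L) ∪ ⋃_i (B_i×α_i).  (1)

Every slice of Z is connected, so Lemma 3.3(a) finishes the proof. ∎

### 3.4. Nested constraints

Let ∂₀ be empty or a single boundary circle of L. Let L₁ ⊂ … ⊂ L_r be connected subsurfaces such that:

- L_j ∩ ∂L = ∂₀;
- each L_j lies in the interior of the next;
- every component of L∖L_j meets ∂L.

Here interiors are taken relative to L. Let S₁ ⊂ … ⊂ S_r be nonempty compact connected subsets of S. Let Map* ⊂ Map(S,L) be defined by the conditions F(S_j) ⊂ int L_j.

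**Theorem 3.5.** *The inclusion Br(S,L) ∩ Map\* → Map\* is a weak homotopy equivalence.*

*Proof.* The hypotheses give a Morse function on L∖int L₁ that has only saddles, has the frontiers of the L_j as level sets, and has ∂L∖∂₀ as its top level. Take a downward gradient flow without saddle connections. Slow it down so that it fixes ∂L, and cut it off inside L₁.

The points flowing to the k-th saddle form the interior of an arc α^k with ends on ∂L. Call k *exterior to j* if this saddle is not in L_j. In that case α^k misses L_j. Thicken the arcs to disjoint strips, with α^k at level 0, so that the k-th strip still misses L_j whenever k is exterior to j.

Let Map′ consist of the maps for which each F(S_j) misses ∂L∖∂₀ and all α^k with k exterior to j. Postcomposition with the flow preserves Map′, Map* and Br(S,L). It carries any compact subset of Map′ into Map*. So it suffices to deform a prepared family in Map* into Br(S,L), within Map′ and rel ∂B.

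Apply Lemma 3.4 with z₀ ∈ S₁. Then apply Lemma 3.3(b) with the set (1). We obtain a deformation F_{b,τ} that ends in Br(S,L).

Let k be exterior to j. The connected set ⋃_τ F_{b,τ}(S_j) misses every α_i in the k-th strip with b ∈ B_i. It contains points outside the strip, so it also misses the region between any two such arcs. Average their levels using a partition of unity. This gives a continuous level t_k(b), zero near ∂B, whose arc is missed by F_{b,τ}(S_j).

All the sets F_{b,τ}(S_j) also miss a fixed collar of ∂L∖∂₀. For a vector t = (t_k), choose a homeomorphism η_t supported in the interiors of the strips that moves level t_k to level 0 outside this collar. Choose it continuously in t, with η₀ = id.

The homotopy η_{λt(b)}∘F_b, for 0 ≤ λ ≤ 1, followed by η_{t(b)}∘F_{b,τ}, lies in Map′ and has the required properties. ∎

## 4. From rational maps to models

Composing the conjugacies of (F3) along a path of hyperbolic maps gives a quasiconformal homeomorphism that is a conjugacy near the Julia set. The motion of the Julia set is unique, since repelling periodic points are dense in it. Hence the isotopy class of this homeomorphism rel the Julia set depends only on the homotopy class of the path. For loops, this class is the monodromy.

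Fix a family f_s in H, with s ∈ S^k, and assume:

**(H)** Either k ≥ 2, or k = 1 and the monodromy is trivial.

To prove Theorem A, we must show that this family is null-homotopic.

Write f = f_{s₀}, with Julia set J and Fatou set Ω. By (H), each s has a well-defined isotopy class rel J of maps w_s: (Ĉ,J) → (Ĉ,J(f_s)). By compactness, these classes are locally represented by continuous families of K-quasiconformal conjugacies near J, with a uniform K and a uniform neighborhood of J.

The following fact is due to Earle and McMullen [EM]. We include a proof.

**Lemma 4.1.** *Let u be quasiconformal and isotopic to the identity rel J. On each Fatou component, u has a lift to 𝔻 that is the identity on the circle.*

*Proof.* Lift the isotopy through a universal covering p of the component, and let ũ be the final lift. Since J has positive capacity, p has radial limits almost everywhere. These limits lie in J.

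Suppose p has a radial limit at ζ. As r → 1, the tracks of the points rζ project to paths that shrink to this limit. If ũ(ζ) ≠ ζ, the tracks have diameters bounded below. Koebe's lemma for functions omitting three values would then make p constant. So ũ fixes almost every point of the circle, and hence every point. ∎

A *trap* for a hyperbolic map is a smoothly bounded compact subsurface of its Fatou set that maps into its own interior and contains all critical values in its interior. High preimages of suitable small disks about the attracting cycles are traps.

**Lemma 4.2.** *There are a trap U for f, with U′ = f⁻¹(U), and a family of smooth embeddings e_s: U′ → Ĉ such that:*

- *e_s(U) is a trap for f_s, with preimage e_s(U′);*
- *F_s = e_s⁻¹ f_s e_s: U′ → U agrees with f on ∂U′.*

*Proof.* On each Fatou component, lift w_s to the disk, replace it by the Douady–Earle extension of its boundary values, and descend. By Lemma 4.1 and (F4), this gives a well-defined continuous family of diffeomorphisms φ_s from Ω to the Fatou set of f_s. Put f̂_s = φ_s⁻¹ f_s φ_s.

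We claim that f̂_s approaches f near J in the hyperbolic C¹ sense, uniformly in s.

Take z_j → J and any parameters s_j. Center universal coverings at z_j, at f(z_j), and at their images under w_{s_j}. Let A_j and A′_j be the lifts of f and f_{s_j} fixing 0. Let u_j and v_j be the lifts of w_{s_j} fixing 0, at the source and the target respectively. Then

v_j A_j = A′_j u_j

on hyperbolic balls whose radii tend to infinity.

The critical values of f are compactly contained in Ω. So A_j has inverse branches on balls whose radii tend to infinity. After passing to a subsequence, A_j converges to a rotation A. We may also assume that u_j and v_j converge on the closed disk to quasiconformal maps u and v, and that A′_j → A′.

The identity vA = A′u shows that A′ is a rotation. By (F4), E(v_j)⁻¹A′_jE(u_j) converges smoothly on compact sets to E(v)⁻¹A′E(u) = A. This proves the claim.

Since the injectivity radius is bounded below, near J there is a unique small vector field ξ_s with f̂_s∘exp ξ_s = f. It tends to zero at J in the hyperbolic C¹ norm, uniformly in s.

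Choose a trap U₀ for f. Choose a smooth function χ: Ω → [0,1] that vanishes on U₀ and equals 1 near Ω∖int f⁻¹(U₀). By the Schwarz lemma, the functions χ∘fⁿ have uniformly bounded hyperbolic gradients. For large n, put

U = f⁻ⁿ(U₀),  Θ_s = exp((χ∘fⁿ)ξ_s).

The map Θ_s is uniformly C¹-close to the identity. On each component it is therefore a covering homotopic to the identity, hence a diffeomorphism. It is the identity on U, and f̂_sΘ_s = f near Ω∖int U′.

The last equality accounts for all d preimages of every point outside int U. Therefore (f̂_sΘ_s)⁻¹(U) = U′, and all critical values lie in int U. Take e_s = φ_sΘ_s. ∎

### Fixing disks around the attracting cycles

The maps F_s induce a self-map of the finite set of components of U, independent of s. Each periodic component L contains exactly one attracting periodic point a_L(s).

The map a_L: S^k → L is null-homotopic. For k ≥ 2, this holds because L is aspherical.

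For k = 1, every loop s ↦ F_s(z) is null-homotopic, as we see by moving z to ∂U′. Hence s ↦ F_s(a_L(s)) is homotopic to F_{s₀}∘a_L. Iterating around the cycle, a_L is homotopic to its image under an arbitrarily high iterate of F_{s₀}. That image lies in a small disk.

Let Δ_L(s) be a small closed disk about a_L(s), of fixed radius in the hyperbolic metric of e_s(int L). By the Schwarz lemma, F_s maps each of these disks into the interior of the next. Using (F1) and (F2), change e_s inside U so that a_L and Δ_L do not depend on s. Write Δ for the union of the disks.

In the polynomial case, let a be the point corresponding to ∞. At a, use instead a small round disk in the Böttcher coordinate ζ_s, in which F_s is ζ ↦ ζ^d. We can make this coordinate independent of s too.

Indeed, parametrized disks centered at a have the homotopy type of a circle. So the only obstruction is a winding number m, when k = 1. For z near a, the loop s ↦ F_s(z) winds (d−1)m times around a. Since F_s⁻¹(a) = {a}, moving z to ∂U′ contracts this loop in L∖{a}. Thus m = 0.

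**Definition.** The *model space* 𝒩 consists of the branched covers G: U′ → U such that:

- G = f on ∂U′;
- G(Δ) ⊂ int Δ;
- every orbit enters Δ.

In the polynomial case we also require G(ζ) = ζ^d on the disk at ∞.

The maps F_s form a family in 𝒩.

## 5. Contracting the family of models

**Convention.** In the polynomial case, all fundamental groups and universal covers in this section are taken after deleting the point corresponding to ∞.

Let L be a periodic component of U, and put π = π₁(L), with base point in Δ_L. Call a connected smooth subsurface V ⊂ int L *admissible* if Δ_L ⊂ int V and every component of L∖V meets ∂L. Then π₁(V) injects into π. Call the subgroups that arise in this way *geometric*.

A *realization* of a chain Γ₁ ≤ … ≤ Γ_r of geometric subgroups is a sequence of admissible subsurfaces with V_j ⊂ int V_{j+1} and π₁(V_j) = Γ_j. The chain may have repetitions.

**Lemma 5.1.** *The intersection of two geometric subgroups is geometric. The space of realizations of any finite chain is nonempty and weakly contractible.*

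*Proof.* First suppose there is no puncture. Give int L a complete hyperbolic metric without cusps. For a nontrivial finitely generated Γ ≤ π, let C(Γ) be the convex hull of its limit set. We claim that Γ is geometric exactly when

g·C(Γ) ∩ C(Γ) = ∅ for all g ∈ π∖Γ.  (2)

Let V be admissible and not a disk. Its boundary curves are essential. By planarity, each component of L∖V is attached along just one of them. So they are pairwise nonisotopic unless V is an annulus. Thus V is isotopic to a neighborhood of a simple closed geodesic, or of an embedded subsurface with geodesic boundary. This gives (2).

Conversely, (2) implies that the compact set C(Γ)/Γ embeds in L. Take a small neighborhood of it. Then use an ambient isotopy whose lift moves a point of C(Γ) to the base point, and which carries a small disk around that point onto Δ_L. The result is admissible and has group Γ.

Finite generation is preserved by intersection, by Howson's theorem. Condition (2) is also preserved, since C(Γ∩Γ′) ⊂ C(Γ) ∩ C(Γ′). This proves the first assertion.

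To realize a chain, use nested neighborhoods of the nested hulls and a point in the smallest nontrivial hull. Use small concentric disks for the trivial groups.

Conversely, any realization can be isotoped into this position, because its boundary curves are disjoint and nesting determines the order of parallel curves. The lifted base point ends in the neighborhood of the smallest nontrivial hull. This neighborhood is connected, so a further isotopy inside it brings the base point and the disks to the chosen position. If every group is trivial, we only need the fact that nested disks about a point are isotopic.

Any two realizations therefore differ by an isotopy whose base point track is null-homotopic. So they are isotopic preserving Δ_L. Their boundary curves are not null-homotopic in L∖Δ_L, and (F2) gives weak contractibility.

In the punctured case, choose the metric so that the punctured disk Δ_L is a funnel. The geometric subgroups are then the finitely generated subgroups that satisfy (2) and contain the peripheral group of this funnel. Adjoin the funnel to each hull neighborhood. The same proof applies, and no motion of the base point is needed. ∎

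**Proposition 5.2.** *The family F_s, s ∈ S^k, extends to a family in 𝒩 over the ball.*

*Proof.* On components of U′ that contain no periodic component of U, extend the family by Theorem 3.1. Every orbit eventually reaches a periodic component of U, so it remains to ensure attraction there.

From now on, L is the union of the periodic components. All subsurfaces and subgroups are taken component by component. The maps F_s induce the same homomorphisms F_* between the groups π, since S^k is connected.

**Step 1: encode attraction by subsurfaces.** Choose a continuous χ: L → [0,1] that vanishes on ⋃_s F_s(Δ) and equals 1 outside int Δ. The sum 3Σ_{n≥1} χ∘F_sⁿ has a uniformly bounded number of nonzero terms.

Approximate this sum within 1/4 by a family of smooth functions. Add a nonnegative function of the collar coordinate that tends steeply to infinity at ∂L and is supported away from every F_s(L). We obtain proper smooth functions ℓ_s on int L, with no critical points near ∂L, such that ℓ_s < 1 on Δ and

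F_s(z) ∉ int Δ  ⟹  ℓ_s(z) > 2 and ℓ_s(F_s(z)) < ℓ_s(z) − 1.  (3)

For a regular value t ≥ 1, take the components of {ℓ_s ≤ t} that contain Δ. Fill in the complementary disks that miss ∂L, and call the result V_t(s). It is admissible. Put V_t(s) = Δ for t < 1. Whenever both sides are defined,

F_s(V_{t+1}(s)) ⊂ int V_t(s).  (4)

Before filling, this follows from (3) and connectedness. Now let D be a filled open disk, and let Q be a component of L∖int V_t(s). Since F_s is open and F_s(∂D) misses Q, the set F_s(D) ∩ Q is open and closed in Q. It misses ∂L, whereas Q meets ∂L. So it is empty, which proves (4).

Put Γ_t(s) = π₁(V_t(s)). These groups increase with t, and F_*Γ_{t+1}(s) ≤ Γ_t(s). Choose N > 1 such that, for all s and all t ≥ N, the level t is regular, Γ_t(s) = π, and F_s(L) ⊂ int V_t(s).

**Step 2: contract the chains of subgroups.** Write the ball as

B = (S^k × [−N,N+1]) / (S^k × {N+1}),

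with coordinates (s,c) and boundary c = −N. Define

Γ_t(s,c) = Γ_t(s) ∩ Γ_{t−c}(s₀).  (5)

At c = −N this equals Γ_t(s). For c ≥ N it equals Γ_{t−c}(s₀). We use the latter formula as the definition when c > N, so that no regularity condition on ℓ_s is needed there.

By Lemma 5.1, these groups are geometric. They increase with t, equal π₁(Δ) for t < 1, and equal π for t ≥ 2N+1. Both terms in (5) satisfy the inclusion from Step 1, so

F_*Γ_{t+1}(b) ≤ Γ_t(b) for all b ∈ B.  (6)

Call a coset τ+ℤ *good at b* if, for every t in it, the levels used in the definition of Γ_t(b) are regular and different from 1. By Sard's theorem, almost every coset is good at b. Goodness is an open condition, and the corresponding groups are locally constant.

Choose a finite open cover (O_i) of B and distinct cosets τ_i+ℤ, good on O_i. Triangulate B so that each closed simplex σ lies in some O_i. Put

T(σ) = ⋃ {τ_i+ℤ : σ ⊂ O_i}.

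If σ′ is a face of σ, then T(σ′) ⊃ T(σ). For t ∈ T(σ), the group Γ_t is constant on σ.

**Step 3: realize the chains.** By induction over skeleta, choose continuous realizations

V_t(b), for b ∈ σ and t ∈ T(σ) ∩ [1,2N+2],

that are compatible with passage to faces. Over ∂B, use the subsurfaces from Step 1. Lemma 5.1 gives each extension over a simplex. Put V_t(b) = Δ for t < 1, and V_t(b) = L for t > 2N+2.

**Step 4: choose the branched covers.** We construct G_b by a second induction over skeleta, subject to

G_b(V_{t+1}(b)) ⊂ int V_t(b) for b ∈ σ and t ∈ T(σ).  (7)

We also prescribe a homotopy class. Let S be a component of U′ that contains a periodic component of U, and let L′ be its image. Fix lifts of the disks of Δ to the universal covers of S and L′. Lift F_s continuously in s, so that it carries the first lifted disk into the second. The restriction of this lift to the preimage of ∂S does not depend on s. We require the corresponding lift of G_b to have the same restriction.

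Over a simplex σ, make the realization constant by (F1). Let 𝒞 be the space of maps in Map(S,L′) that satisfy (7) and the condition on lifts.

The space 𝒞 is nonempty and weakly contractible. To see this, construct the lift equivariantly, first on the nested subsurfaces V_{t+1} in increasing order, and then on the rest of S with the prescribed boundary values. On V_{t+1}, the target is the distinguished lift of int V_t. This target is contractible because V_t is π₁-injective, and (6) provides the required equivariance. So each step extends a section of a bundle with contractible fibers. The same construction works with parameters.

Thus 𝒞 is a component of a space Map* as in Theorem 3.5. The target chain there consists of the disk of Δ and the V_t with 1 ≤ t ≤ 2N+2. That theorem shows that 𝒞 ∩ Br(S,L′) is nonempty and weakly contractible.

For the component at ∞ in the polynomial case, keep the map ζ ↦ ζ^d on its disk Δ_∞. Apply the same argument to

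S∖int Δ_∞ → L′∖int F_s(Δ_∞),

with ∂₀ = ∂F_s(Δ_∞), and with the lift prescribed over ∂Δ_∞ as well.

The maps already chosen on the faces of σ satisfy the conditions for σ. Hence they extend over σ. The given family on ∂B satisfies all the conditions, by (4) and the choice of N.

Finally, (7) for a single coset shows that G_b(Δ) ⊂ int Δ and that an iterate of G_b maps L into Δ. So G_b ∈ 𝒩. ∎

## 6. Return to parameter space

Let G_b, for b in the closed unit ball B, be the family from Proposition 5.2. Extending G_b by f outside U′ gives a family of branched covers of the sphere. Lemma 2.1 therefore applies to these maps and their iterates.

### Step 1: make the models holomorphic

On each disk Δ_L, fix a boundary point q_L. For s ∈ ∂B, let κ_s be the uniformization of Δ_L for the conformal structure given by e_s, normalized by a_L ↦ 0 and q_L ↦ 1. By (F2), extend this to a family of normalized homeomorphisms κ_b onto the closed unit disk. These define conformal structures on Δ.

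Pull these structures back by G_b, and let κ′_b be the resulting normalized uniformizations of the disks. They are continuous in b, by Lemma 2.1 and Radó's theorem.

Put θ_b = (κ′_b)⁻¹κ_b on Δ. Extend θ_b across a thin outer collar by linearly interpolating its boundary values to the identity, and extend by the identity elsewhere. Choose the collar so thin that every G_b maps it into int Δ.

Then G_bθ_b lies in 𝒩 and is holomorphic on int Δ for the structure κ_b. For b ∈ ∂B we have θ_b = id. Replace G_b by G_bθ_b. In the polynomial case, leave the disk at ∞ unchanged, with its Böttcher coordinate.

Choose n such that G_bⁿ(U′) ⊂ int Δ for all b. Pulling back by G_bⁿ gives a conformal structure on int U′ for which G_b is holomorphic. Over ∂B, this is the structure given by e_s.

By Lemma 2.1, each component of U′ has a continuous family of embeddings in the sphere that are conformal in the interior. Using one sphere for each component, we may regard G_b as a continuous family of holomorphic maps between varying plane domains.

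Choose an inner collar of ∂U that misses every G_b(U) and all critical values. Trim U along the core geodesics of these annuli, and call the result X_b. Put X′_b = G_b⁻¹(X_b). We obtain proper holomorphic maps

g_b: X′_b → X_b, with X_b ⊂ int X′_b.

The boundaries are smooth and vary continuously in the smooth topology. There are no critical points on ∂X′_b. By the Schwarz lemma, every orbit converges to an attracting cycle. For s ∈ ∂B, we identify X_s with a trap for f_s, and g_s with the restriction of f_s.

### Step 2: lift the contraction by surgery

Put b = (1−τ)s, for s ∈ ∂B and 0 ≤ τ ≤ 1. Choose diffeomorphisms ψ_{s,τ}: X′_s → X′_b, continuous in the C¹ topology, such that

- ψ_{s,0} = id;
- ψ_{s,τ}(X_s) = X_b;
- g_b ψ_{s,τ} = ψ_{s,τ} f_s on ∂X′_s.

To do so, choose them on ∂X_s, lift them through the coverings to ∂X′_s, and extend by (F1). In the polynomial case, require them also to match the points corresponding to ∞.

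Define P_{s,τ} to be ψ_{s,τ}⁻¹ g_b ψ_{s,τ} on X′_s, and f_s elsewhere. This is a quasiregular map of degree d.

Put the conformal structure pulled back by ψ_{s,τ} on X′_s. Spread it over the Fatou set of f_s by pulling back under the first entry map to X′_s. Since f_s is holomorphic, the resulting Beltrami coefficients μ_{s,τ} have norms uniformly less than one. Each is invariant under P_{s,τ}.

These coefficients converge almost everywhere when the parameters converge. Indeed, convergence holds at every Fatou point of the limiting map f_s whose orbit avoids ∂X′_s, and the remaining points have zero area.

By (F5), the solutions W_{s,τ} of the Beltrami equation that fix 0, 1, ∞ vary continuously. Hence

f_{s,τ} = W_{s,τ} P_{s,τ} W_{s,τ}⁻¹

is a continuous family of rational maps with f_{s,0} = f_s. Every critical point lies in W_{s,τ}(X′_s), where all orbits are attracted. So these maps are hyperbolic. In the polynomial case ∞ is totally invariant, so they are polynomials.

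### Step 3: the final family is constant

Write h_s = f_{s,1}. There is a continuous family of conformal embeddings j_s: X′₀ → Ĉ that conjugate the single model g₀ to h_s. The set j_s(X₀) is a trap for h_s, with preimage j_s(X′₀).

We use the standard pullback argument. Fix s, let s′ range over a small ball about s, and write X = j_s(X₀) and X′ = j_s(X′₀). Extend j_{s′}j_s⁻¹ from X to a family of diffeomorphisms u₀ of the sphere, equal to the identity when s′ = s.

All critical values lie inside the traps. So covering homotopy successively defines homeomorphisms u_n, equal to the identity when s′ = s, such that

h_{s′} u_{n+1} = u_n h_s, and u_{n+1} = j_{s′}j_s⁻¹ on X′.

These maps have uniformly bounded dilatation. By induction, u_n is conformal on h_s⁻ⁿ(int X), and u_{n+1} = u_n there.

They therefore converge to a quasiconformal conjugacy that is conformal on the Fatou set. Since the Julia set has zero area, this conjugacy is Möbius. So the conjugacy class of h_s is locally constant in s, and hence constant.

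### Conclusion

Fixed points of hyperbolic maps are distinct, so their ordering continues along the homotopy f_{s,τ}. In the polynomial case, the finitely many choices of affine normalization continue in the same way. We obtain a homotopy in H.

Its final map sends the connected sphere S^k into the finite set lying over one conjugacy class. That map is therefore constant.

Thus every family satisfying (H) is null-homotopic. The case k = 1 shows that the monodromy is injective. The cases k ≥ 2 give π_k(H) = 0. Since H is a manifold, its universal cover is contractible. This proves Theorem A. ∎
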